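# SAMPLING INEQUALITIES FOR U-STATISTICS WITH FREE LABELS

Claude

*Autonomous unpublished manuscript*

We study U-statistics whose $k$ sample points may be given arbitrary labels from a finite alphabet. For square integrable kernels with values in a space of type 2, the set of attainable values is within $O(k^{-1/2})$ of its population counterpart. Consequently, $O(\varepsilon^{-2})$ random vertices determine the maximum cut density of a graph up to $\varepsilon$, and the same holds for every dense constraint satisfaction problem. This is optimal and improves the earlier bound $O(\varepsilon^{-4})$. We also obtain the optimal rate in the sampling lemma for the cut norm and determine the dependence on the size of the alphabet up to a logarithmic factor.

**1. Introduction.** Many parameters of a large graph are maxima over all labellings of its vertices, the maximum cut being the model example. Goldreich, Goldwasser and Ron [9] discovered that the density of the maximum cut can be estimated within $\varepsilon$ from a random set of vertices whose size is polynomial in $1/\varepsilon$ and independent of the graph. Alon, Fernandez de la Vega, Kannan and Karpinski [3] showed that a sample of size $O(\varepsilon^{-4}\log(1/\varepsilon))$ suffices for constraint satisfaction problems of any fixed arity. The logarithm was removed by Rudelson and Vershynin [18] for arity two and by Mathieu and Schudy [14] in general. The natural lower bound is of order $\varepsilon^{-2}$, and to the best of our knowledge the exponent 4 has not been improved, even for the maximum cut. The same gap appears in the theory of graph limits, where the First Sampling Lemma ([8]; [13], Chapter 10) estimates the cut norm of a kernel from $k$ points with error $O(k^{-1/4})$. An error term of order $k^{-1/2}$ is obtained in [18], but with a constant factor in front of the cut norm, so it does not give an additive estimate.

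In this paper we close this gap. The quantities in question are suprema of U-statistics. We regard a U-statistic as an empirical process in one argument, indexed by test functions built from the remaining arguments. As in Adamczak [2], we then randomize by Gaussian variables and use Slepian's lemma to replace a norm of each block of coordinates by a linear form. Comparison inequalities of this kind were applied to the cut norm in [18]; see also [15]. To avoid losing a constant factor, we add a minimax argument. It produces a single labelling of the population which imitates a given labelling of the sample on all test functions at once. This step is related to the use of support functions in the law of large numbers for random sets [4].

Section 2 contains the basic inequality for Banach space valued kernels. In Section 3 we consider bounded kernels, make the dependence on the order and on the alphabet explicit, and show that the latter is nearly optimal. In Section 4 we determine the sample complexity and the nonadaptive query complexity of the maximum cut, and give applications to the cut norm, graph partitions and free energies.

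## 2. Estimates for square integrable kernels.

2.1. *Basic definitions and notation.* Write $I_n=\{1,\dots,n\}$ and $(n)_d=n(n-1)\cdots(n-d+1)$. Fix integers $d,q\ge2$ and $k\ge d$. Let $X_1,\dots,X_k$ be independent, with common law $P$ on a measurable space $\Sigma$. We call the elements of $I_q$ *labels* and put $S=\Sigma\times I_q$. A *kernel* is a measurable function $h:S^d\to B$, where $(B,|\cdot|)$ is a separable Banach space. No degeneracy is assumed. Let

$$\bar h(x_1,\dots,x_d)=\max_{a\in I_q^d}|h((x_1,a_1),\dots,(x_d,a_d))|,\qquad \|h\|_2=\Big(\int\bar h^2\,dP^{\otimes d}\Big)^{1/2}.$$

We always assume that $\|h\|_2<\infty$.

DEFINITION 1. For $\sigma\in I_q^k$, let

$$U_k(\sigma)=\frac1{(k)_d}\sum_{i_1,\dots,i_d\text{ distinct}}h((X_{i_1},\sigma_{i_1}),\dots,(X_{i_d},\sigma_{i_d})),$$

and let $\mathcal R_k=\{U_k(\sigma):\sigma\in I_q^k\}$.

DEFINITION 2. A *labelling* of a probability measure $\mu$ on $\Sigma$ is a probability measure $w$ on $S$ with first marginal $\mu$. We write $\mathcal L(\mu)$ for the set of such $w$, and $w_x$ for the conditional law of the label at $x$. Put

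$$U(w)=\int h\,dw^{\otimes d},\qquad \mathcal R=\{U(w):w\in\mathcal L(P)\}.$$

Our aim is to estimate the Hausdorff distance $\operatorname{Haus}(\mathcal R_k,\mathcal R)$. For real kernels, we also write $V_k=\max\mathcal R_k$ and $V=\sup\mathcal R$.

REMARK. Clearly $|V_k-V|\le\operatorname{Haus}(\mathcal R_k,\mathcal R)$. Drawing the pairs $(X_i,\sigma_i)$ independently from $w\in\mathcal L(P)$ shows that $\mathbb EV_k\ge V$. The difficulty lies in the opposite bound, since the best labels depend on the whole sample.

REMARK. The letter $K$ denotes universal constants, and $K_{d,q}$ constants depending only on $d$ and $q$. Their values may change from line to line. By $\varepsilon_i$ and $\gamma_i,\gamma_{ia}$ we denote Rademacher and standard Gaussian variables, independent of each other and of everything else.

2.2. *The inequality in spaces of type 2.* Let $T_2(B)$ be the least constant such that $\mathbb E|\sum\gamma_ib_i|^2\le T_2(B)^2\sum|b_i|^2$ for all finite sequences in $B$.

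THEOREM 1. *For every kernel $h$,*

$$\mathbb E\operatorname{Haus}(\mathcal R_k,\mathcal R)\le K_{d,q}\,T_2(B)\,\frac{\|h\|_2}{\sqrt k}.$$

We begin with three reductions, none of which increases $\|h\|_2$ or $\sup|h|$.

First, averaging $h$ over permutations of its arguments changes neither $\mathcal R_k$ nor $\mathcal R$. So we assume that $h$ is symmetric.

Second, replacing $h$ by $h'$ changes $\mathbb E\operatorname{Haus}(\mathcal R_k,\mathcal R)$ by at most $2\|h-h'\|_2$. Conditional expectations with respect to products of finite partitions of $\Sigma$ approximate $h$ in this norm. We may thus assume that $h$ depends only on the labels and on the cells of a finite partition. Then $\mathcal R$ and the law of $\mathcal R_k$ depend on $P$ only through the masses of the cells. So we may take each cell to be an interval carrying a multiple of Lebesgue measure.

Third, we redefine $h$ to be zero whenever two of its $d$ points coincide. As $P$ has no atoms, this changes neither $\mathcal R$ nor, almost surely, $\mathcal R_k$.

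Let $P_k$ be the empirical measure of the sample. The measure $u_\sigma=k^{-1}\sum_i\delta_{(X_i,\sigma_i)}$ belongs to $\mathcal L(P_k)$, and

$$U(u_\sigma)=\theta_kU_k(\sigma),\qquad \theta_k:=\frac{(k)_d}{k^d}\ge1-\frac{d^2}{2k}.\tag{1}$$

Let $X_1',\dots,X_k'$ be an independent copy of the sample, with empirical measure $P_k'$.

DEFINITION 3. For a finite measure $\mu$ on $\Sigma$, let $\mathcal G(\mu)$ be the convex hull of the functions

$$g(z)=\int\langle\phi,h(z,z_2,\dots,z_d)\rangle\,w_2(dz_2)\cdots w_d(dz_d),\qquad z\in S.$$

Here $\phi$ ranges over the unit ball of $B^*$, and $w_2,\dots,w_d$ over probability measures on $S$ whose first marginals are at most $\mu$. Put

$$\mathcal G=\mathcal G(P+P_k),\qquad\mathcal G'=\mathcal G(P+P_k+P_k'),$$

$$\rho=\max_{A_1,\dots,A_k}\mathbb E_\varepsilon\sup_{g\in\mathcal G'}\frac1k\sum_{i=1}^k\varepsilon_i\max_{a\in A_i}g(X_i,a),$$

where the $A_i$ range over nonempty subsets of $I_q$.

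The classes $\mathcal G\subseteq\mathcal G'$ are convex, symmetric and bounded. For each label, their members are constant on every cell, apart from the points of the two samples. In particular, both classes are finite dimensional. The suprema below depend, almost surely, only on the cells into which the sample points fall, so there are no questions of measurability.

The main ingredient of the proof is the following lemma.

LEMMA 1. *We have $\mathbb E\operatorname{Haus}(\theta_k\mathcal R_k,\mathcal R)\le6d\,\mathbb E\rho$.*

PROOF. Consider the seminorm $|w|_{\mathcal G}=\sup_{g\in\mathcal G}\int g\,dw$ on signed measures. For $u\in\mathcal L(P_k)$ and $v\in\mathcal L(P)$,

$$u^{\otimes d}-v^{\otimes d}=\sum_{j=1}^du^{\otimes(j-1)}\otimes(u-v)\otimes v^{\otimes(d-j)}.$$

Integrate $\langle\phi,h\rangle$ against this identity. By the symmetry of $h$, each term on the right has the form $\int g\,d(u-v)$ with $g\in\mathcal G$. Hence

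$$|U(u)-U(v)|\le d\,|u-v|_{\mathcal G}.\tag{2}$$

Write $g^*(x)=\max_ag(x,a)$. Choosing the best label at each point gives

$$\max_{w\in\mathcal L(\mu)}\int g\,dw=\int g^*\,d\mu.\tag{3}$$

Define

$$\Delta_+=\sup_{g\in\mathcal G}\int g^*\,d(P_k-P),\qquad\Delta_-=\sup_{g\in\mathcal G}\int g^*\,d(P-P_k).$$

Both are nonnegative, since $0\in\mathcal G$.

Fix $u\in\mathcal L(P_k)$. A labelling $v\in\mathcal L(P)$ acts on $\mathcal G$ through the masses which it gives to the pairs (cell, label), and these range over a compact convex set. The minimax theorem and (3) therefore yield

$$\min_{v\in\mathcal L(P)}|u-v|_{\mathcal G}=\sup_{g\in\mathcal G}\Big(\int g\,du-\int g^*\,dP\Big)\le\Delta_+.$$

By (1) and (2), every point of $\theta_k\mathcal R_k$ is within $d\Delta_+$ of $\mathcal R$.

Conversely, fix $v\in\mathcal L(P)$. The same argument gives $u\in\mathcal L(P_k)$ with $|v-u|_{\mathcal G}\le\Delta_-$. Choose the labels $\sigma_i$ independently, with laws $u_{X_i}$. By symmetrization,

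$$\mathbb E_\sigma|u-u_\sigma|_{\mathcal G}\le2\,\mathbb E_\sigma\mathbb E_\varepsilon\sup_{g\in\mathcal G}\frac1k\sum_i\varepsilon_ig(X_i,\sigma_i)\le2\rho.$$

Thus $|v-u_\sigma|_{\mathcal G}\le\Delta_-+2\rho$ for some $\sigma$. Using (2) again, we obtain

$$\operatorname{Haus}(\theta_k\mathcal R_k,\mathcal R)\le d(\Delta_++\Delta_-+2\rho).\tag{4}$$

It remains to estimate $\Delta_\pm$. The class $\mathcal G$ depends on the first sample but not on the second. Hence

$$\Delta_+\le\mathbb E_{X'}\sup_{g\in\mathcal G}\int g^*\,d(P_k-P_k')\le\mathbb E_{X'}\sup_{g\in\mathcal G'}\frac1k\sum_i\big(g^*(X_i)-g^*(X_i')\big).$$

The larger class $\mathcal G'$ is unchanged when $X_i$ and $X_i'$ are exchanged, for any set of indices $i$. We may therefore insert random signs:

$$\mathbb E\Delta_+\le\mathbb E\sup_{g\in\mathcal G'}\frac1k\sum_i\varepsilon_i\big(g^*(X_i)-g^*(X_i')\big)\le2\,\mathbb E\rho.$$

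The same bound holds for $\Delta_-$, and (4) completes the proof. $\square$

The next lemma is the linearization step of [2], Section 3.1, with a maximum in place of the Euclidean norm.

LEMMA 2. *For every bounded $T\subseteq\mathbb R^{k\times q}$ and nonempty sets $A_i\subseteq I_q$,*

$$\mathbb E\sup_{t\in T}\sum_i\varepsilon_i\max_{a\in A_i}t_{ia}\le\sqrt{\frac\pi2}\;\mathbb E\sup_{t\in T}\sum_{i,a}\gamma_{ia}t_{ia}.$$

PROOF. Write $\gamma_i=\varepsilon_i|\gamma_i|$. By Jensen's inequality, the left-hand side is at most $\sqrt{\pi/2}\,\mathbb E\sup_tY_t$, where $Y_t=\sum_i\gamma_i\max_{a\in A_i}t_{ia}$. Put $Z_t=\sum_{i,a}\gamma_{ia}t_{ia}$. The maximum is 1-Lipschitz for the Euclidean norm, so $\mathbb E(Y_s-Y_t)^2\le\mathbb E(Z_s-Z_t)^2$ for all $s,t$. For centered Gaussian processes this implies $\mathbb E\sup Y_t\le\mathbb E\sup Z_t$, by the Sudakov–Fernique form of Slepian's lemma (see [12], Chapter 3). $\square$

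PROOF OF THEOREM 1. Put $\mu=P+P_k+P_k'$. For every $g\in\mathcal G'$,

$$\sum_{i,a}\gamma_{ia}g(X_i,a)\le\sum_{b_2,\dots,b_d\in I_q}\int\Big|\sum_{i,a}\gamma_{ia}h((X_i,a),(y_2,b_2),\dots,(y_d,b_d))\Big|\,\mu^{\otimes(d-1)}(dy).$$

The right-hand side does not depend on $g$. By Lemma 2, the type 2 inequality and the Cauchy–Schwarz inequality,

$$\rho\le\frac{K_{d,q}T_2(B)}k\Big(\sum_i\int\bar h(X_i,y)^2\,\mu^{\otimes(d-1)}(dy)\Big)^{1/2}.$$

Expand $\mu^{\otimes(d-1)}$ into $3^{d-1}$ products. Each resulting integral is an average of values of $\bar h^2$ at $d$ points. Either these points are independent with law $P$, or two of them coincide and the value is zero. The expectation of the sum in parentheses is therefore at most $3^{d-1}k\|h\|_2^2$, and

$$\mathbb E\rho\le K_{d,q}T_2(B)\|h\|_2/\sqrt k.$$

Finally, (1) gives

$$\mathbb E\operatorname{Haus}(\mathcal R_k,\theta_k\mathcal R_k)\le\frac{d^2}{k}\,\mathbb E\max_\sigma|U_k(\sigma)|\le\frac{d^2}k\|h\|_2.\tag{5}$$

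The theorem follows from Lemma 1. $\square$

## 3. The bounded case.

The constant obtained in Theorem 1 grows exponentially with $d$ and polynomially with $q$. For bounded kernels, much better estimates are available. We allow values in $\ell_\infty^m$, which amounts to treating $m$ real kernels simultaneously.

3.1. *Dependence on the order and on the alphabet.* For $D>0$, put

$$\Gamma(k,q,D)=\sqrt{\frac Dk}\,\min\Big\{\sqrt q,\ \sqrt{\log2q}\,\log\Big(2+\frac k{D\log2q}\Big)\Big\}.$$

THEOREM 2. *Let $B=\ell_\infty^m$ and $|h|\le1$, and put $D=\log(2m(3q)^{d-1})$. Then*

$$\mathbb E\operatorname{Haus}(\mathcal R_k,\mathcal R)\le Kd\,\Gamma(k,q,D).$$

*Moreover, for all $t\ge0$,*

$$\mathbb P\big(\operatorname{Haus}(\mathcal R_k,\mathcal R)>Kd\,\Gamma(k,q,D)+t\big)\le\exp\Big(-\frac{kt^2}{2d^2}\Big).$$

We will need one more lemma. Its proof combines Maurey's empirical method with chaining by change of measure, in the spirit of [5].

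LEMMA 3. *Let $\nu_0$ be a probability measure, and let $\mathcal N$ be the set of probability measures $\nu\le e^D\nu_0$. For measurable functions $f_{ia}$ with $|f_{ia}|\le1$ and nonempty sets $A_i\subseteq I_q$,*

$$\mathbb E\sup_{\nu\in\mathcal N}\frac1k\sum_{i=1}^k\varepsilon_i\max_{a\in A_i}\int f_{ia}\,d\nu\le K\,\Gamma(k,q,D).$$

PROOF. By Jensen's inequality, for every bounded function $F$ of $t$ variables and every $\nu\in\mathcal N$,

$$\int F\,d\nu^{\otimes t}\le Dt+\log\int e^F\,d\nu_0^{\otimes t}.\tag{6}$$

Take $t=1$ and $F=\lambda\sum_{i,a}\gamma_{ia}f_{ia}$, where $\lambda>0$. Then

$$\mathbb E\sup_{\nu\in\mathcal N}\sum_{i,a}\gamma_{ia}\int f_{ia}\,d\nu\le\frac D\lambda+\frac{\lambda kq}2.$$

Optimizing in $\lambda$ and using Lemma 2 gives the bound $K\sqrt{qD/k}$.

For the second bound, put $l=\log2q$ and $t_s=2^s\lceil l\rceil$ for $s\ge0$. Define

$$\psi_{i,s}(\omega)=\max_{a\in A_i}\frac1{t_s}\sum_{j=1}^{t_s}f_{ia}(\omega_j).$$

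Hoeffding's inequality and a union bound over $a$ show that, for every $\nu$,

$$\int\Big(\psi_{i,s}-\max_{a\in A_i}\int f_{ia}\,d\nu\Big)^2d\nu^{\otimes t_s}\le\frac{Kl}{t_s}\le K2^{-s}.\tag{7}$$

Let $\xi_{i,0}=\psi_{i,0}$ and $\xi_{i,s}=\psi_{i,s}-\psi_{i,s-1}$ for $s\ge1$. These functions do not depend on $\nu$. By (7) and $|\psi_{i,0}|\le1$, we have $\int\xi_{i,s}^2\,d\nu^{\otimes t_s}\le K2^{-s}$.

Apply (6) with $t=t_s$ to

$$F=\lambda\sum_i\varepsilon_i\xi_{i,s}-\frac{\lambda^2}2\sum_i\xi_{i,s}^2.$$

Since $\mathbb E_\varepsilon e^F\le1$ pointwise, we obtain

$$\mathbb E\sup_{\nu\in\mathcal N}\sum_i\varepsilon_i\int\xi_{i,s}\,d\nu^{\otimes t_s}\le\frac{Dt_s}\lambda+K\lambda k2^{-s}.$$

For the best $\lambda$, the right-hand side is at most $K\sqrt{kDl}$.

Let $N$ be the least nonnegative integer with $2^N\ge k/(Dl)$. By (7), the sum $\sum_{s\le N}\int\xi_{i,s}\,d\nu^{\otimes t_s}$ differs from $\max_{a\in A_i}\int f_{ia}\,d\nu$ by at most $K2^{-N/2}\le K\sqrt{Dl/k}$. The expectation in the lemma is thus at most $K(N+2)\sqrt{Dl/k}$. Since $N+2\le K\log(2+k/(Dl))$, the proof is complete. $\square$

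PROOF OF THEOREM 2. Make the reductions of Section 2.2, and let $h_1,\dots,h_m$ be the coordinates of $h$. For $\omega=(\eta,j,z_2,\dots,z_d)\in\{-1,1\}\times I_m\times S^{d-1}$, put

$$f_{ia}(\omega)=\eta\,h_j((X_i,a),z_2,\dots,z_d).$$

Define $\nu_0$ by making all coordinates of $\omega$ independent. The coordinates $\eta$ and $j$ are uniform. Each $z_r$ consists of a point with law $\frac13(P+P_k+P_k')$ and an independent uniform label.

The unit ball of $B^*$ is the convex hull of the signed coordinate functionals. Therefore, for each $g\in\mathcal G'$, there is a probability measure $\nu\le2m(3q)^{d-1}\nu_0$ such that $g(X_i,a)=\int f_{ia}\,d\nu$ for all $i$ and $a$. Lemma 3, applied conditionally on both samples, gives $\rho\le K\Gamma(k,q,D)$. The left-hand side of (5) is at most $\min\{1,d^2/k\}\le d/\sqrt k$, so Lemma 1 yields the first assertion.

Changing one $X_i$ moves every $U_k(\sigma)$, and hence the Hausdorff distance, by at most $2d/k$. By the bounded differences inequality [16], a function of $k$ independent variables with differences at most $c$ exceeds its mean by $t$ with probability at most $\exp(-2t^2/(kc^2))$. This gives the second assertion. $\square$

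3.2. *Optimality for large alphabets.* For real kernels of order two, Theorem 2 gives

$$\mathbb EV_k-V\le K\frac{\log q}{\sqrt k}\log\Big(2+\frac k{\log^2q}\Big).$$

Only the last factor can be superfluous. The example below uses a consistency test based on an error correcting code, a device familiar from two-prover games (see, e.g., [1]).

PROPOSITION 1. *Let $L\ge1$, $q=4^L$ and $d=2$. There is a real kernel with $|h|\le1$ such that, for all $k\ge2$,*

$$\mathbb EV_k-V\ge\frac1{8\sqrt{1+3k/L^2}}.$$

PROOF. Let a point be $x=(r,c,s,y)$, uniform on $I_L\times I_L\times\{-1,1\}\times\mathbb F_2^L$. Let a label be $a=(\alpha,\beta)\in\mathbb F_2^L\times\mathbb F_2^L$. Put

$$h((x,a),(x',a'))=\tfrac12\mathbf 1\{\langle\alpha,y'\rangle=\beta'_r\}+\tfrac18\,s\,(-1)^{\alpha_c}.$$

Fix $w\in\mathcal L(P)$. Let $p_r(\alpha)$ be the probability that $\langle\alpha,y'\rangle=\beta'_r$ when $(x',a')$ has law $w$. Two distinct linear forms disagree at half of the vectors $y'$, so $p_r(\alpha)+p_r(\tilde\alpha)\le3/2$ whenever $\alpha\ne\tilde\alpha$. We have

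$$U(w)\le\frac1{L^2}\sum_{r,c}\frac12\sum_{s=\pm1}\max_\alpha\Big(\tfrac12p_r(\alpha)+\tfrac18s(-1)^{\alpha_c}\Big).$$

Fix $(r,c)$. If the two maxima are attained at the same $\alpha$, their average is at most $1/2$. Otherwise it is at most $3/8+1/8$. Hence $V\le1/2$.

Given the sample, let $W_{rc}$ be the sum of the $s_i$ over those $i$ with $(r_i,c_i)=(r,c)$. Choose $Z\in\mathbb F_2^{L\times L}$ with $(-1)^{Z_{rc}}W_{rc}=|W_{rc}|$. Let $\alpha_i$ be the $r_i$th row of $Z$, and let $\beta_i=Zy_i$. With these labels every indicator equals one, so

$$V_k\ge\frac12+\frac1{8k}\sum_{r,c}|W_{rc}|.$$

With $\lambda=k/L^2$, we have $\mathbb EW_{rc}^2=\lambda$ and $\mathbb EW_{rc}^4\le\lambda+3\lambda^2$. Hölder's inequality gives $\mathbb E|W_{rc}|\ge\lambda/\sqrt{1+3\lambda}$, and the claim follows. $\square$

## 4. Applications.

4.1. *Constraint satisfaction and the maximum cut.* An *instance* $\mathcal C$ with $n$ variables, arity $d$ and alphabet $I_q$ is a family of functions $c_{\mathbf i}:I_q^d\to[0,1]$, indexed by the $d$-tuples $\mathbf i$ of distinct elements of $I_n$. Its value is

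$$\operatorname{val}(\mathcal C)=\max_{\sigma\in I_q^n}\frac1{(n)_d}\sum_{\mathbf i}c_{\mathbf i}(\sigma_{i_1},\dots,\sigma_{i_d}).$$

For $A\subseteq I_n$, let $\mathcal C_A$ be the instance induced on $A$, with its value normalized by $(\#A)_d$.

THEOREM 3. *Let $\varepsilon,\eta\in(0,1/2)$, and let $A$ be a uniformly random $k$-element subset of $I_n$, where*

$$k\ge\frac K{\varepsilon^2}\Big(d^3\min\big\{q\log q,\ \log^2q\,\log^2(d/\varepsilon)\big\}+d^2\log(1/\eta)\Big).$$

*Then, for every instance $\mathcal C$,*

$$\mathbb P\big(|\operatorname{val}(\mathcal C_A)-\operatorname{val}(\mathcal C)|>\varepsilon\big)\le\eta.$$

PROOF. Restricting an optimal assignment to $A$ shows that $\mathbb E\operatorname{val}(\mathcal C_A)\ge\operatorname{val}(\mathcal C)$.

For the reverse bound, let $P$ be uniform on $I_n$. Put $h((i_1,a_1),\dots,(i_d,a_d))=c_{\mathbf i}(a)$ for distinct indices, and $h=0$ otherwise. Then $U(w)$ is affine in each $w_x$ separately, so its maximum is attained at a deterministic labelling. Thus $V=\theta_n\operatorname{val}(\mathcal C)$, where $\theta_n=(n)_d/n^d\ge1/2$ because $n\ge k\ge d^2$.

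We couple $A$ with a sample as follows. Take $Y_1,\dots,Y_k$ independent with law $P$ and independent of $A$. Choose a uniformly random injection $\iota$ of the set $\{Y_1,\dots,Y_k\}$ into $A$, and put $X_i=\iota(Y_i)$. Unconditionally, the $X_i$ are independent with law $P$. Given $A$, any $d$ of them are distinct with probability $\theta_n$, and in that case they form a uniform $d$-tuple of distinct elements of $A$. Labelling the sample by an optimal assignment for $\mathcal C_A$, we get

$$\mathbb E(V_k\mid A)\ge\theta_n\operatorname{val}(\mathcal C_A).$$

Now apply Theorem 2 with $m=1$, so that $D\le Kd\log q$. By the assumption on $k$,

$$0\le\mathbb E\operatorname{val}(\mathcal C_A)-\operatorname{val}(\mathcal C)\le2(\mathbb EV_k-V)\le Kd\,\Gamma(k,q,D)\le\varepsilon/2.$$

Replacing one element of $A$ changes $\operatorname{val}(\mathcal C_A)$ by at most $d/k$. The martingale obtained by exposing the elements of $A$ one at a time therefore has increments bounded by $d/k$. By Azuma's inequality, $\operatorname{val}(\mathcal C_A)$ deviates from its mean by more than $\varepsilon/2$ with probability at most $2\exp(-k\varepsilon^2/(8d^2))\le\eta$. $\square$

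REMARK. Subsampling for large alphabets was studied in [6]. Rescale the kernel of Proposition 1 to $[0,1]$ and replace each point by many variables. For small $\varepsilon$, the resulting instances need $k\ge K^{-1}\varepsilon^{-2}\log^2q$ for the bias of $\operatorname{val}(\mathcal C_A)$ to be at most $\varepsilon$. In particular, no bound linear in $\log q$ can hold.

REMARK. By Hoeffding's inequality and a union bound over the $q^k$ assignments, $\operatorname{val}(\mathcal C_A)$ can be estimated within $\varepsilon$ from $Kk\varepsilon^{-2}\log q$ random constraints. Thus $K_{d,q}\varepsilon^{-4}$ nonadaptive queries suffice for every arity.

For a graph $G$ on $n$ vertices, let $\operatorname{mc}(G)$ be the size of its maximum cut divided by $\binom n2$. We say that a randomized algorithm *estimates* $\operatorname{mc}$ if, for every $G$, it queries entries of the adjacency matrix and with probability at least $2/3$ returns a number within $\varepsilon$ of $\operatorname{mc}(G)$. It is *nonadaptive* if the queries do not depend on earlier answers.

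THEOREM 4. *Let $0<\varepsilon\le1/12$, and let $n$ be sufficiently large in terms of $\varepsilon$.*

(i) *The least number of vertices which an algorithm estimating $\operatorname{mc}$ must involve in its queries is between $K^{-1}\varepsilon^{-2}$ and $K\varepsilon^{-2}$.*

(ii) *The least number of queries of a nonadaptive algorithm estimating $\operatorname{mc}$ is between $K^{-1}\varepsilon^{-4}$ and $K\varepsilon^{-4}$.*

PROOF. Both upper bounds follow from Theorem 3 with $d=q=2$ and $\eta=1/3$, by querying all pairs in $A$.

For the lower bounds, we use the standard second moment calculation for a planted partition. Put $\beta=12\varepsilon$. Under $\mathbb P_0$, edges are present independently with probability $1/2$. Under $\mathbb P_1$, the vertices receive independent random signs $s_i$, and then the edges $ij$ are present independently with probabilities $(1-\beta s_is_j)/2$.

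By Hoeffding's inequality, with probability tending to one, $\operatorname{mc}(G)\le1/4+o(1)$ under $\mathbb P_0$ and $\operatorname{mc}(G)\ge1/4+3\varepsilon-o(1)$ under $\mathbb P_1$. So an algorithm estimating $\operatorname{mc}$ distinguishes the two laws with advantage at least $1/4$. After fixing its random bits, we may assume that it is deterministic.

Suppose that it reads a fixed set $Q$ of $M$ pairs. The two laws of the answers are at total variation distance at least $1/4$, so their chi-square divergence is at least $1/4$. On the other hand, writing $\tau_i=s_is_i'$ for an independent copy $s'$ of $s$,

$$1+\chi^2=\mathbb E\prod_{ij\in Q}(1+\beta^2\tau_i\tau_j)\le\mathbb Ee^{\beta^2\xi},\qquad\xi=\sum_{ij\in Q}\tau_i\tau_j.$$

We have $\mathbb E\xi=0$. Bonami's inequality for polynomials of degree two gives $\|\xi\|_r\le(r-1)\|\xi\|_2\le r\sqrt M$ for $r\ge2$ (see [17], Chapter 9). Hence

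$$\chi^2\le\sum_{r\ge2}\big(e\beta^2\sqrt M\big)^r.$$

This forces $e\beta^2\sqrt M\ge1/3$, which proves (ii).

Now let the algorithm be adaptive and involve at most $k$ vertices. Both laws are invariant under permutations of the vertices. Renaming the vertices in order of first appearance therefore does not change the law of the answers. So the algorithm can be simulated by reading all pairs in $I_k$. The preceding bound gives $\binom k2\ge K^{-1}\varepsilon^{-4}$, which proves (i). $\square$

Since Theorem 1 involves only the $L^2$-norm of the kernel, it also gives relative estimates for sparse graphs, a setting considered in [6] and [7].

COROLLARY 1. *Let $G$ have $n$ vertices and average degree $\Delta>0$. Sample $k$ vertices with replacement, and let $G_k$ be the graph on $I_k$ in which $i$ and $j$ are adjacent when $X_i$ and $X_j$ are. With $V=(1-1/n)\operatorname{mc}(G)$,*

$$\mathbb E|\operatorname{mc}(G_k)-V|\le KV\sqrt{\frac n{k\Delta}}.$$

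PROOF. Take $q=2$ and $h((x,a),(y,b))=\mathbf 1\{xy\in E(G),\,a\ne b\}$. Then $V_k=\operatorname{mc}(G_k)$, the population value is $V$, and $\|h\|_2^2=\Delta/n$. Some cut contains half of the edges, so $V\ge\Delta/(2n)$. Apply Theorem 1. $\square$

4.2. *Cut norms, partitions and free energies.* For $W\in L^2(P\otimes P)$, define

$$\|W\|_\square=\sup_{A,A'}\Big|\int_{A\times A'}W\,dP^{\otimes2}\Big|,\qquad\|W[X]\|_\square=\frac1{k^2}\max_{A,A'\subseteq I_k}\Big|\sum_{i\in A,\,j\in A',\,i\ne j}W(X_i,X_j)\Big|.$$

COROLLARY 2. *We have*

$$\mathbb E\big|\,\|W[X]\|_\square-\|W\|_\square\big|\le K\|W\|_2/\sqrt k.$$

*If $|W|\le1$, the difference exceeds $(K+t)/\sqrt k$ in absolute value with probability at most $e^{-t^2/8}$.*

PROOF. Use labels $(a,b)\in\{0,1\}^2$ and the kernel $h((x,a,b),(x',a',b'))=ab'W(x,x')$. Then $\mathcal R$ consists of the integrals $\int f(x)g(x')W(x,x')\,dP^{\otimes2}$ with $0\le f,g\le1$. Hence $\sup_{r\in\mathcal R}|r|=\|W\|_\square$, while $\theta_k\max_{r\in\mathcal R_k}|r|=\|W[X]\|_\square$. Apply Theorems 1 and 2. $\square$

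The kernel $W(x,y)=\mathbf 1_A(x)\mathbf 1_A(y)$ with $P(A)=1/2$ shows that the rate is optimal.

Our results also control all partitions at once, as needed for the partition problems of [9]. For $W:\Sigma^2\to[0,1]$, the *profile* of a labelling consists of the $q$ proportions of the labels and the $q^2$ normalized total weights between ordered pairs of labels. Formally, it is $U_k(\sigma)$ or $U(w)$ for the kernel

$$h((x,a),(x',a'))=\big(e_a,\;W(x,x')\,e_a\otimes e_{a'}\big)\in\ell_1^{q+q^2}.$$

COROLLARY 3. *The expected Hausdorff distance, in the $\ell_1$-norm, between the sets of profiles of the sample and of the population is at most $Kq^{3/2}/\sqrt k$.*

PROOF. Embed $\ell_1^{q+q^2}$ isometrically in $\ell_\infty^m$ with $m=2^{q+q^2}$. Apply Theorem 2 to $h/2$, noting that $D\le Kq^2$. $\square$

Finally, for a real kernel, consider the free energy of the sample and its mean-field counterpart:

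$$F_k=\frac1k\log\sum_{\sigma\in I_q^k}e^{kU_k(\sigma)},\qquad F=\sup_{w\in\mathcal L(P)}\Big(U(w)+\int\operatorname{Ent}(w_x)\,P(dx)\Big).$$

Here $\operatorname{Ent}$ is Shannon's entropy. Polynomial sample bounds for free energies, with a larger exponent, were proved in [11].

COROLLARY 4. *We have $F\le\mathbb EF_k\le F+K_{d,q}(1+\|h\|_2)/\sqrt k$.*

PROOF. For the first inequality, apply the Gibbs variational principle to the product measure $\bigotimes_iw_{X_i}$ and take expectations.

For the second, we use the perturbation bound of Hazan and Jaakkola [10]. Independent centered Gumbel variables $\zeta_1,\dots,\zeta_q$ satisfy

$$\mathbb E\max_a(t_a+\zeta_a)=\log\sum_ae^{t_a}.\tag{8}$$

Apply (8) successively to the $k$ labels, with independent copies $\zeta_{i,a}$, and move all expectations outside the maxima. This gives

$$F_k\le\mathbb E_\zeta\max_\sigma\Big(U_k(\sigma)+\frac1k\sum_i\zeta_{i,\sigma_i}\Big).$$

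The maximum is the quantity $V_k$ for the enlarged space $\Sigma\times\mathbb R^q$ and the kernel obtained by adding to $h$ the Gumbel variable selected by the label of its first argument. This kernel has norm at most $\|h\|_2+K_{d,q}$.

By Theorem 1, it remains to check that its population value is at most $F$. Let a label $a$ with law $\pi$ be coupled in any way with $\zeta$. By (8),

$$\mathbb E\zeta_a\le\mathbb E\max_b(\zeta_b+\log\pi_b)-\mathbb E\log\pi_a=\operatorname{Ent}(\pi).$$

Applying this conditionally on the point $x\in\Sigma$ completes the proof. $\square$

REMARK. Two questions are left open. We do not know whether the factor $\log^2(d/\varepsilon)$ in Theorem 3 can be removed when $q$ is unbounded. Nor do we know whether the lower bound in Theorem 4(ii) holds for adaptive algorithms.
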